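# Supersonic flow past a delta wing: attached shocks for every sweep angle up to detachment

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the global existence of three-dimensional steady conical potential flow on the compression side of a flat delta wing, with the shock attached to both leading edges. The result holds for every convex pressure law, in particular for every polytropic gas, and needs no smallness assumption on the sweep angles, the angle of attack or the shock strength. The only hypothesis is that a plane attached shock exists at each leading edge, and this hypothesis is also necessary. The shock is a convex free boundary, and the flow may pass continuously from hyperbolic to elliptic type across sonic arcs. Existence was previously known for sweep angles close to zero, and for the Chaplygin gas, whose shock position is known in advance.

## 1. Introduction

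### 1.1 The problem

Steady potential flow is governed by
$$\operatorname{div}(\rho v)=0,\qquad \tfrac12|v|^2+h(\rho)=\tfrac12M^2,\qquad v=\nabla\Phi, \tag{1.1}$$
where $h(\rho)=\int_1^\rho c^2(\varrho)\,d\varrho/\varrho$. We assume that the sound speed $c(\rho)$ is smooth, positive and nondecreasing. This includes $c^2=\rho^{\gamma-1}$ for every $\gamma\ge1$.

Write $X=(x,y,z)$. The incoming flow has $\rho=c=1$, Mach number $M>1$ and velocity
$$U=(0,-a,b),\qquad a=M\sin\alpha,\quad b=M\cos\alpha,\quad 0<\alpha<\pi/2 .$$
The wing is the sector $\{y=0,\ \xi_-z<x<\xi_+z\}$, where $\xi_\pm=\pm\cot\sigma_\pm$. The sweep angles $\sigma_\pm\in(0,\pi/2)$ may differ. The leading edges are the rays through $X_\pm=(\xi_\pm,0,1)$, and the compression side is $y>0$.

We seek conical flows $\Phi=z\,\phi(\xi,\eta)$, where $(\xi,\eta)=(x/z,y/z)$. We identify rays with points of the $(\xi,\eta)$-plane and call $X_\pm$ the *tips*. Put
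$$\omega=X/|X|,\qquad w=v\cdot\omega=\Phi/|X|,\qquad V=v-w\omega,\qquad L=|V|/c .$$
Since $D^2\Phi\,\omega=0$, equation (1.1) reads
$$\Delta\Phi-c^{-2}D^2\Phi[V,V]=0. \tag{1.2}$$
As an equation for $\phi$, it is elliptic where $L<1$ and hyperbolic where $L>1$.

**Definition.** An *attached-shock solution* is a pair $(f,\phi)$ with the following properties.

- $f\in C^1[\xi_-,\xi_+]$, $f(\xi_\pm)=0$, and $f>0$ in between.
- $\phi\in C^1(\overline\Omega)$, where $\Omega=\{0<\eta<f(\xi)\}$. Also $\rho>1$ on $\overline\Omega$, and (1.1) holds in distributions in the cone over $\Omega$.
- $v_y=0$ on the wing.
- On the shock $\eta=f(\xi)$, with unit normal $n$ pointing into the cone over $\Omega$, we have $\Phi=U\cdot X$ and $\rho\,v\cdot n=U\cdot n>0$.

### 1.2 The result

For $J\ge0$ let $E(J)=h(\rho)$, where $\rho\geq1$ solves
$$J^2=2h(\rho)\,\frac{\rho-1}{\rho+1}. \tag{1.3}$$
As we check in Section 2, a plane shock through each edge can turn the flow parallel to the wing exactly when
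$$M\cos\alpha\cos\sigma_\pm\ \ge\ \min_{t>0}\frac{t^2-a^2+2E(\sqrt{a^2+t^2})}{2t}. \tag{A}$$
This is the classical detachment criterion in the plane normal to the edge.

Assume (A). Let $\eta=\ell_\pm(\xi)$ be the weaker of the plane shocks through $X_\pm$, and let $k_\pm$ be its slope. Let $v_\pm$ be the uniform velocity behind it, with associated quantities $c_\pm,\phi_\pm,V_\pm,L_\pm$.

Let $O_\pm$ be the ray of $v_\pm$, and let $F_\pm$ be the ray of the orthogonal projection of $v_\pm$ on the shock plane. Let $T_\pm$ be the closed triangle $O_\pm F_\pm X_\pm$, and set
$$\Sigma_\pm=\{X\in T_\pm:\ L_\pm(X)\ge1\}.$$
We call the tip $X_\pm$ *supersonic*, *sonic* or *subsonic* according as $L_\pm(X_\pm)$ is $>1$, $=1$ or $<1$. In the first case $\Sigma_\pm$ is the corner cut off from $T_\pm$ by an arc of the Mach cone of $v_\pm$. In the second it is the point $X_\pm$, and in the third it is empty.

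**Theorem.** *An attached-shock solution exists if and only if (A) holds at both edges. In that case there is one with the following properties.*

1. *$f$ is concave, $f'(\xi_\pm)=k_\pm$, and $v(X_\pm)=v_\pm$.*
2. *$\Sigma_\pm\subset\overline\Omega$, and $v=v_\pm$ on $\Sigma_\pm$.*
3. *On $\overline\Omega\setminus(\Sigma_+\cup\Sigma_-\cup\{X_+,X_-\})$ we have $L<1$, the flow and the shock are $C^\infty$, and the shock curve contains no straight segment.*
4. *$-a<v_y\le0$ and $(v_-)_x\le v_x\le (v_+)_x$ on $\overline\Omega$.*

Equality is allowed in (A), and the two tips may be of different types.

The theorem also gives complete flow fields around solid bodies. Let $\mathcal B$ be the convex cone spanned by $X_+$, $X_-$ and $U$. It is a flat-bottomed delta wing whose other two faces are parallel to the stream. Extended by $U\cdot X$ outside the shock layer, $\Phi$ is a weak entropy solution in all of $\mathbb R^3\setminus\mathcal B$.

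We do not prove uniqueness. We also do not treat the expansion side of a plate of zero thickness, or flows with vorticity.

### 1.3 Earlier work

The problem has been studied numerically and formally since Fowell [11] and Babaev [2]. S. Chen [6] constructed a linear approximation. To our knowledge, the best existence theorem for a polytropic gas is that of Chen and Yi [7], which requires the sweep angle to be close to zero.

Long and Yi [16] pointed out the need for a theory at realistic sweep angles, and supplied one for the Chaplygin gas. It was extended to symmetric detached configurations by Long [15], and to $\Lambda$-shaped wings by Han, Long and Yuan [12]. For that gas shocks are characteristic, so there is no free boundary, and ellipticity reduces to a lower bound on $\phi$. Neither simplification is available here.

Large-data theorems of this kind are known for two-dimensional unsteady self-similar flow, through the work of Chen and Feldman [4], Elling and Liu [10], and Bae, Chen and Feldman [3]. They concern a different equation and do not apply to the delta wing.

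### 1.4 Method

The works [3, 4, 10] pose a boundary value problem in a region bounded by the sonic arcs or by nearby arcs, and then control its solution at those arcs. We impose no condition there. Instead we make the equation uniformly elliptic in the *entire* shock layer, including its hyperbolic part, and solve the resulting free boundary problem from tip to tip (Section 4).

One barrier bounds the shock strength from below (Section 5). A second shows that the regularized flow is exponentially close to $v_\pm$ beyond the sonic arcs (Section 6). A maximum principle for $L$ then removes the regularization everywhere else (Sections 7 and 8).

Several ingredients have precedents. Elliptic cutoffs are used in [4]. The maximum principle for $L^2$ plus a small weight, in the interior and on the shock, is due to Elling and Liu [9, 10]; see [17] for an ellipticity principle for conical flow. Convexity of self-similar shocks was proved by Chen, Feldman and Xiang [5]. Our proof of convexity is a level-set argument in the style of Radó. For the polytropic shock polar, see Elling [8].

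## 2. Plane shocks

### 2.1 The shock polar

Consider a compressive shock with downstream unit normal $n$, and put $U_n=U\cdot n$ and $v_n=v\cdot n$. The jump conditions are
$$U-v=Jn,\qquad \rho v_n=U_n>0,\qquad U_n^2-v_n^2=2h(\rho),\qquad\rho>1 .$$
They give $v_n^2=2h/(\rho^2-1)$ and (1.3).

**Lemma 1.** *The function $E$ is convex and increasing, with $E(0)=0$, $E'(0)=1$ and $E(J)>J^2/2$ for $J>0$. Behind every compressive shock,*
$$v_n<c\qquad\text{and}\qquad v_nE'(J)<c^2. \tag{2.1}$$

*Proof.* Since $d\log\rho/dh=c^{-2}$, the function $\log\rho$ is concave and increasing in $h\geq0$. So is $(\rho-1)/(\rho+1)=\tanh(\frac12\log\rho)$. By (1.3), $J$ is a geometric mean of concave increasing functions of $h$. Hence its inverse $E$ is convex. Also $J\sim h$ as $h\to0$, and $J^2<2h$.

Next, $h\le c^2\log\rho<c^2(\rho^2-1)/2$, which gives $v_n<c$. Logarithmic differentiation of (1.3) with respect to $h$ gives
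$$\frac{2}{JE'}=\frac1h\Big(1+\frac{U_nv_n}{c^2}\Big).$$
Since $2h=J(U_n+v_n)$, we get $v_nE'/c^2=(U_nv_n+v_n^2)/(U_nv_n+c^2)<1$. ∎

Define a strictly convex function and a compact convex set by
$$H(P)=\tfrac12|P|^2+E(|P|)-U\cdot P,\qquad \mathcal K=\{H\le0\}\subset\mathbb R^3 .$$
For $P=Jn\ne0$, the equation $H(P)=0$ reads
$$U_n=J/2+E(J)/J=J\rho/(\rho-1).$$
So it holds exactly when $v=U-P$ is the state behind a compressive shock with normal $n$.

The function $J/2+E(J)/J$ increases from $1$ to $\infty$. Hence the ray through $n$ meets $\mathcal K$ in a segment $[0,\mathsf J(U_n)]\,n$. Here $\mathsf J$ is continuous, vanishes for $U_n\le1$, and is smooth, increasing and less than $U_n$ for $U_n>1$. At $P\in\partial\mathcal K\setminus\{0\}$,
$$N:=\nabla H(P)=E'(J)\,n-v,\qquad N\cdot P>0. \tag{2.2}$$
The inequality follows from $H(0)=H(P)=0$ and strict convexity.

### 2.2 The edge states

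Let $d_\pm=(\mp\sin\sigma_\pm,0,\cos\sigma_\pm)$. The vectors $P$ with $P\cdot X_\pm=0$ and $(U-P)_y=0$ are $P=-a\mathbf e_y+td_\pm$. For them,
$$H(P)=\tfrac12(t^2-a^2)+E(\sqrt{a^2+t^2})-tb\cos\sigma_\pm\ >\ t^2-tb\cos\sigma_\pm . \tag{2.3}$$
So all zeros lie in $0<t<b\cos\sigma_\pm$, and a zero exists exactly when (A) holds. For any attached-shock solution, $U-v(X_\pm)$ is such a zero. **This proves that (A) is necessary.**

From now on assume (A). Let $t_\pm$ be the smallest zero, with corresponding vectors $P_\pm,n_\pm,N_\pm$. Then
$$v_\pm=b\mathbf e_z-t_\pm d_\pm,\qquad k_+<0<k_-,\qquad N_\pm\cdot d_\pm\le0,\qquad N_\pm\cdot X_\pm=-b .$$
Since $\mathbf e_z$ is a positive combination of $d_\pm$ and $X_\pm$, we have $(N_\pm)_z<0$.

We record the geometry of $T_+$; that of $T_-$ is analogous. From $0<t_+<b\cos\sigma_+$ we get $O_+=(\xi_+^0,0)$ with $0<\xi_+^0<\xi_+$. Projection on the shock plane keeps the component of $v_+$ along the edge, and multiplies its $d_+$-component by $a^2/(a^2+t_+^2)$. Hence the abscissa of $F_+$ lies in $(\xi_+^0,\xi_+)$.

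All three vertices make acute angles with $v_+$. So on $T_+$ the function $L_+$ increases with the angle from $v_+$, and its sublevel sets are convex. Finally $L_+(O_+)=0$ and $L_+(F_+)=v_+\cdot n_+/c_+<1$. Thus $L_+<1$ on the side $O_+F_+$, and $\Sigma_+$ has the form described in Section 1.2.

### 2.3 The shock condition in terms of lines

For a line $\ell(\xi)=k\xi+j$, put
$$\mathbf n_\ell=(k,-1,j),\qquad m(\ell)=\max\{t\ge0:\ t\,\mathbf n_\ell\in\mathcal K\}.$$
The function $m$ is continuous, is smooth where it is positive, and has convex superlevel sets. We have $P_\pm=a\mathbf n_{\ell_\pm}$ and $m(0)=\mathsf J(a)<a$.

For $y\ge0$ write
$$\Psi=U\cdot X-\Phi=z\psi,\qquad \psi=b-a\eta-\phi .$$
The wing condition is $\psi_\eta=-a$. The shock conditions are $\psi=0$ and $-\psi_\eta=m(\ell)>0$, where $\ell$ is the tangent line of $f$. In that case $\nabla\Psi=m(\ell)\mathbf n_\ell$.

**Lemma 2.** *For each $k$ in a neighbourhood of $[k_+,k_-]$ there is a lowest line $\ell^k=k\xi+j_a(k)$ with $m=a$. The function $j_a$ is smooth and convex, and $\partial_jm(\ell^k)>0$. For $j<j_a(k)$, $m$ is less than $a$ and nondecreasing in $j$. Moreover*
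$$\ell^{k_\pm}=\ell_\pm,\qquad \ell^k(\xi_\pm)\ge0\ \text{ for } k\in[k_+,k_-],\qquad 0<aj_a(0)<b .$$

*Proof.* The function $(k,j)\mapsto H(a\mathbf n_\ell)$ is convex. It is negative just above $\ell_\pm$, because $(N_\pm)_z<0$. So it takes negative values for every $k$ in a neighbourhood of $[k_+,k_-]$, and $N_z<0$ at its lowest zero $j_a(k)$. This gives the smoothness and convexity of $j_a$, the identity $\ell^{k_\pm}=\ell_\pm$, and $\partial_jm=-aN_z/(N\cdot\mathbf n_\ell)>0$ at $\ell^k$. Monotonicity below $\ell^k$ follows from the convexity of the superlevel sets of $m$.

The convex function $k\mapsto\ell^k(\xi_+)$ vanishes at $k_+$. Its derivative there is $N_+\cdot d_+/((N_+)_z\sin\sigma_+)\ge0$. Hence it is nonnegative for $k\geq k_+$. The other tip is symmetric.

In particular $j_a(0)\ge0$, and equality is excluded by $m(0)<a$. Finally, (2.3) with sweep angle $0$ gives $aj_a(0)<b$. ∎

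We set $\mathcal L=\{\ell:\ k_+\le k\le k_-,\ j\le j_a(k)\}$.

## 3. The regularized problem

Besides the maximum principle, Hopf's lemma and Schauder theory, we use two classical results on elliptic equations.

**(E1) Local estimates for oblique problems** (Lieberman and Trudinger [14]; see also [13]). Let $D$ be a smooth planar domain. Let $W\in C^{2,1/2}(\overline D)$ take values in a fixed compact interval and solve
$$A^{ij}(\cdot,W,DW)W_{ij}+A^0(\cdot,W,DW)=0\ \text{ in } D,\qquad \partial_{\rm out}W=G(\cdot,W,\partial_{\rm tan}W)\ \text{ on }\partial D .$$
Suppose that the data are smooth and that $(A^{ij})$ is uniformly elliptic. Suppose also that, for large values of the gradient argument, $A^{ij}$ and $G$ are independent of it and $A^0$ is a polynomial of degree at most two in it. Then $W$ is smooth. Each of its derivatives on $\overline D\cap B_r$ is bounded in terms of $r$, the interval, and the data on $\overline D\cap B_{2r}$.

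These hypotheses are a special case of the natural structure conditions of [14]. The higher derivatives follow from Schauder theory.

**(E2) The Bers–Nirenberg representation** (see [1]). Let $u\in C^2$ solve a uniformly elliptic equation $A^{ij}u_{ij}=0$ in a Jordan domain $D$. Then $u_1-iu_2$ is a holomorphic function composed with a homeomorphism of the plane. Consequently:

- $u_1$ and $u_2$ obey the maximum principle.
- If $Du$ is constant on an open set, or has constant boundary values on an arc, then $u$ is affine.
- (Lindelöf's theorem.) Suppose $Du$ is bounded, is continuous on $\overline D$ except at finitely many boundary points, and has one-sided limits along $\partial D$ at these points. Then $Du$ extends continuously to $\overline D$.

**Regularizing the equation.** Regard $c^2$ as a function of $|v|^2\le M^2$, and extend it smoothly and positively to larger values. For $0<\varepsilon<1/4$ choose a smooth convex function $\kappa$ with
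$$\kappa(\Lambda)=1-\Lambda\ \text{ for }\Lambda\le1-2\varepsilon,\qquad \kappa(\Lambda)=\varepsilon\ \text{ for }\Lambda\ge1 .$$
Then $\kappa\ge\max(1-\Lambda,\varepsilon)$ and $-1\le\kappa'\le0$. Replace (1.2) by
$$\mathbf A:D^2\Phi=0,\qquad \mathbf A=I-\big(1-\kappa(L^2)\big)\frac{V\otimes V}{|V|^2}. \tag{3.1}$$
The matrix $\mathbf A$ is smooth in $(X,v)$ and satisfies $\varepsilon I\le\mathbf A\le I$. Equation (3.1) agrees with (1.2) where $L^2\le1-2\varepsilon$. In the $(\xi,\eta)$-plane it reads
$$A^{ij}\phi_{ij}=0,\qquad A^{ij}=\mathbf A[\mathbf t_i,\mathbf t_j],\quad \mathbf t_1=(1,0,-\xi),\quad \mathbf t_2=(0,1,-\eta).$$
For bounded $\xi,\eta,v$, the $A^{ij}$ and their first derivatives are bounded independently of $\varepsilon$. Every uniform flow solves (3.1).

**Regularizing the shock condition.** Let $0<\delta<a/2$. Let $\Theta$ be smooth and nondecreasing, with $\Theta=\delta$ near $0$ and $\Theta(t)=t$ for $t\ge2\delta$.

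Choose a smooth cutoff $\chi_1(k,j)\in[0,1]$ that equals $1$ on $\mathcal L$, is nonincreasing in $j$, and is supported in a small neighbourhood of $\mathcal L$. By Lemma 2 we may assume that, on this neighbourhood, $m\le2a$ and $m$ is nondecreasing in $j$. Put
$$\mu=\chi_1\Theta(m)+2a(1-\chi_1).$$
Then $\mu$ is smooth, and:

- $\delta\le\mu\le2a$ and $\partial_j\mu\ge0$.
- $\mu=2a$ when $|k|$ or $j$ is large.
- On $\mathcal L$ we have $\mu=\Theta(m)\le a$, with equality exactly on the lines $\ell^k$.

A star will denote the union of a set with its mirror image in $\eta=0$; for $\Omega$ we set $\Omega^*=\{|\eta|<f(\xi)\}$. The regularized problem is to find $f$ and a function $\phi$, even in $\eta$, such that
$$A^{ij}\phi_{ij}=0\ \text{ in }\Omega^*,\qquad \psi=0\ \text{ and }-\psi_\eta=\mu(\ell)\ \text{ on }\eta=f(\xi), \tag{3.2}$$
where $\ell$ is the tangent line of $f$. Evenness gives the wing condition.

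## 4. Solving the regularized problem

**Proposition 3.** *Problem (3.2) has a solution $\phi\in C^1(\overline{\Omega^*})$, smooth except at the tips, such that:*

1. *$f$ is concave, positive between the tips and zero at them, and its tangent lines lie in $\mathcal L$.*
2. *$\psi\le a(\ell^k(\xi)-\eta)$ on $\overline\Omega$ for all $k\in[k_+,k_-]$.*
3. *$v(X_\pm)=v_\pm$.*
4. *$ak_+\le\psi_\xi\le ak_-$ and $-a\le\psi_\eta\le-\delta$ on $\overline\Omega$.*

### Step 1. Reduction to a strip

Write $\phi=b-aR$, so that $\psi=a(R-\eta)$. Let $\lambda(\xi)=(\xi-\xi_-)(\xi_+-\xi)$, and define a coordinate $\tau\in\mathbb R$ by $d\xi/d\tau=\lambda$. We seek the graph of $R$ in the form
$$(\xi,\eta,R)=\big(\xi(\tau),\ s\lambda W,\ \lambda W\big),\qquad(\tau,s)\in\mathbb R\times[-1,1],$$
with $W(\tau,s)>0$ even in $s$. The shock is $s=1$. Put
$$p=W_\tau+\lambda'W,\qquad q=\frac{W_s}{W},\qquad Y=\begin{pmatrix}1&0\\ sp&W(1+sq)\end{pmatrix}.$$
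The Jacobian matrix of $(\tau,s)\mapsto(\xi,\eta)$ is $\lambda Y$. Where $1+sq>0$, the chain rule gives
$$R_\xi=\frac p{1+sq},\qquad R_\eta=\frac q{1+sq}, \tag{4.1}$$
$$\lambda(1+sq)\,Y^TD^2R\;Y=Q[W]:=\begin{pmatrix}p_\tau&Wq_\tau\\ Wq_\tau&W(q_s-q^2)\end{pmatrix}.$$
The difference $Q[W]-D^2W$ is a polynomial of degree two in $DW$.

Let $\chi(s,p,q)\in[0,1]$ be smooth, compactly supported in $\{1+sq>0\}$, and invariant under $(s,q)\mapsto(-s,-q)$. Require $\chi=1$ on the set
$$|s|\le 1,\qquad sq\ge0,\qquad |q|\le a/\delta,\qquad|p|\le(a/\delta)\max|k_\pm| . \tag{4.2}$$
Put $\tilde A=\chi\,Y^{-1}AY^{-T}+(1-\chi)I$, where $A=(A^{ij})$ is evaluated using (4.1). We shall solve
$$\tilde A:Q[W]=0\ \text{ for }|s|<1,\qquad \partial_{\rm out}W=W\Big(\frac a\mu-1\Big)\ \text{ for }|s|=1, \tag{4.3}$$
where $\mu$ is evaluated at $(k,j)=(p,\lambda W-\xi p)$. Where $\chi=1$, this is problem (3.2).

### Step 2. Existence on the strip

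A large constant $W_1>1$ is a strict supersolution. Indeed $Q[W_1]=\operatorname{diag}(-2\lambda W_1,0)$, so $\tilde A:Q<0$. On the boundary, $j=W_1(\lambda-\xi\lambda')\ge W_1\lambda(0)$ is large, so $a/\mu-1=-1/2<0$.

For small $W_0>0$, let $\underline W=W_0/(1-W_0s^2)$. Then $q=2s\underline W$ and
$$Q[\underline W]=\operatorname{diag}(-2\lambda\underline W,\ 2\underline W^2).$$
As $W_0\to0$, the quantities $p,q,\eta,R$ tend to $0$, so $\chi=1$ and $v\to b\mathbf e_z$. Since
$$|\mathbf t_2|^2-(v\cdot\mathbf t_2)^2/c^2\le A^{22}\le|\mathbf t_2|^2,$$
we get $\underline W^2\tilde A^{22}\to1$, while $\tilde A^{11}=A^{11}$ stays bounded. Hence $\tilde A:Q[\underline W]\to2$. On the boundary, $q\to0$ while $a/\mu-1\to a/\mu(0)-1>0$. So $\underline W$ is a strict subsolution for small $W_0$. Both $W_0$ and $W_1$ can be chosen **independently of $\varepsilon$**.

For $l\ge3$ let $D_l$ be a smooth bounded subdomain of the strip, symmetric in $s$ and containing $[-l,l]\times(-1,1)$. Let $\zeta_l(\tau)\in[0,1]$ be smooth, supported in $(-l,l)$, and equal to $1$ on $[1-l,l-1]$. For $\zeta=t\zeta_l$ with $0\le t\le1$, consider
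$$\begin{aligned}\zeta\,\tilde A:Q[W]+(1-\zeta)(\Delta W+1-W)&=0&&\text{in }D_l,\\ \partial_{\rm out}W-\zeta W(a/\mu-1)-(1-\zeta)(1-W)&=0&&\text{on }\partial D_l .\end{aligned}$$
For small $W_0$, the functions $\underline W$ and $W_1$ are strict barriers for every $t$. So a solution lying between them touches neither.

The left sides define a smooth homotopy of Fredholm maps of index zero, from the open set of even $W\in C^{2,1/2}(\overline{D_l})$ with $\underline W<W<W_1$ into the even elements of $C^{1/2}(\overline{D_l})\times C^{1,1/2}(\partial D_l)$. Its zero set is compact, by (E1) and the strictness of the barriers. Fredholm maps are locally proper, so Smale's mod 2 degree [18] is defined near the zero set and does not depend on $t$. At $t=0$ the map is an affine isomorphism with zero $W=1$, so the degree is $1$. Hence there is a solution at $t=1$.

Let $l\to\infty$ and use (E1). We obtain an even solution of (4.3) with $W_0\le W\le W_1$, all of whose derivatives are bounded on the strip.

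### Step 3. The surface is a graph

Divide (4.3) by $W\tilde A^{11}$ and differentiate in $s$. Since $p_s=pq+Wq_\tau$, the result is
$$q_{\tau\tau}+\frac{p+W_\tau}{W}\,q_\tau+\partial_s\Big(\frac{2\tilde A^{12}}{\tilde A^{11}}\,q_\tau+\frac{\tilde A^{22}}{\tilde A^{11}}\,(q_s-q^2)\Big)=0 .$$
The complex number $\mathcal Z=1+sq+iq$ never lies in $(-\infty,0]$. Its argument $\vartheta\in(-\pi,\pi)$ satisfies
$$q_\tau=|\mathcal Z|^2\vartheta_\tau,\qquad q_s-q^2=|\mathcal Z|^2\vartheta_s .$$
So $\vartheta$ solves a uniformly elliptic linear equation with bounded coefficients and no zeroth-order term. Bounded solutions of such an equation on a strip obey the maximum principle. To see this, compare with small multiples of the supersolution $(e^{2C}-e^{Cs})\cosh(C'\tau)$, with $C$ large and $C'$ small.

On $s=\pm1$ we have $1+sq=a/\mu>0$ and $|\tan\vartheta|=|1-\mu/a|\le1$. Hence $|\vartheta|\le\pi/4$ everywhere. This says $1+sq\ge|q|$, and therefore $1+sq\ge1/2$.

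Thus the strip is mapped diffeomorphically onto $\overline{\Omega^*}\setminus\{X_\pm\}$, where $f=\lambda W(\cdot,1)$. The function $R$ is continuous at the tips and has bounded gradient. It solves the uniformly elliptic equation $(Y\tilde AY^T):D^2R=0$, and the boundary conditions in (3.2) hold.

### Step 4. Comparison with plane shocks

Fix a line $\ell$ and put $u=\psi-\mu(\ell)(\ell(\xi)-\eta)$ on $\overline\Omega$. The graph of $f$ is not straight, so $\psi$ is not affine. By (E2), $u$ is not constant on any open set. We have the following restrictions on local extrema of $u$ relative to $\overline\Omega$, away from the tips.

- **(a)** There is none in $\Omega$.
- **(b)** On the wing, a local maximum requires $\mu(\ell)<a$, and a local minimum requires $\mu(\ell)>a$.
- **(c)** On the shock, there is no local maximum with $u\ge0$ and no local minimum with $u\le0$.

Statement (a) is the strong maximum principle. Statement (b) is Hopf's lemma, since $u_\eta=\mu(\ell)-a$ on the wing.

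For (c), note that $u=\mu(\ell)(f-\ell)$ on the shock. At an extremum, the tangent line of $f$ is therefore $\tilde\ell=\ell+u/\mu(\ell)$, and $u_\eta=\mu(\ell)-\mu(\tilde\ell)$. If $u\ge0$, then $u_\eta\le0$ because $\partial_j\mu\ge0$. At a maximum this contradicts Hopf's lemma. Minima are treated in the same way.

Take $\ell=\ell^k$. Then $\mu(\ell)=a$, and $u\le0$ at the tips by Lemma 2. So (a)–(c) give $u\le0$, which is assertion 2.

In particular $f\le\ell^k$ for all $k\in[k_+,k_-]$, and the concave envelope $\hat f$ of $f$ obeys the same bounds. Since $\hat f\le\ell_\pm$ with equality at $\xi_\pm$, the slopes of $\hat f$ lie in $[k_+,k_-]$. Hence its supporting lines at interior points lie in $\mathcal L$.

Suppose $f\ne\hat f$. Then there are $\ell\in\mathcal L$ and $\xi_1<\xi_2$ such that $f\le\ell$ everywhere, $f<\ell$ on $(\xi_1,\xi_2)$, and $f=\ell$ at $\xi_1$ and $\xi_2$. For this line, $\mu(\ell)\le a$ and $u\le0$ on the closed shock. Choose a shock point $X_0$ over $(\xi_1,\xi_2)$, and write $u(X_0)=-2u_0<0$.

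The component of $\{u<-u_0\}$ in $\overline\Omega$ that contains $X_0$ contains a negative local minimum. By (a)–(c) this minimum is at a tip, say $X_+$. Then $\ell(\xi_+)>0$, so $\xi_2<\xi_+$.

At $X_2=(\xi_2,f(\xi_2))$ we have $u=0$, and by (c) this is not a local maximum. So the component of $\{u>-u_0\}$ that contains $X_2$ contains a positive local maximum. This must be a point $X_3$ of the open wing.

We now have disjoint paths in $\overline\Omega$ from $X_0$ to $X_+$ and from $X_2$ to $X_3$. But the points occur on the Jordan curve $\partial\Omega$ in the order $X_0,X_2,X_+,X_3$, so the paths must meet. This contradiction proves assertion 1.

### Step 5. The tips

As $\xi\to\xi_+$, the tangent lines of the concave function $f$ converge to a line $\ell\in\mathcal L$ through $X_+$. Let $k$ be its slope. Along the upper and lower boundaries of $\Omega^*$ respectively,
$$DR\to\big(k\mu(\ell)/a,\ \pm(1-\mu(\ell)/a)\big).$$
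By Lindelöf's theorem in (E2), the two limits agree and $DR$ is continuous at $X_+$. Hence $\mu(\ell)=a$, and so $m(\ell)=a$.

Thus $a\mathbf n_\ell=-a\mathbf e_y+td_+$ is a zero of $H$. Since $k\ge k_+$, we have $t\le t_+$. But $t_+$ is the smallest zero, so $\ell=\ell_+$. The other tip is symmetric, and assertion 3 follows.

### Step 6. Removing the cutoff $\chi$

On the shock, $D\psi=\mu\,(f',-1)$ with $\delta\le\mu\le a$ and $k_+\le f'\le k_-$. Apply the maximum principle to $R_\xi$ in $\Omega^*$ and to $R_\eta$ in $\Omega$. This gives assertion 4.

For $s\ge0$ we therefore have $0\le R_\eta\le1-\delta/a$, and so
$$1+sq=(1-sR_\eta)^{-1}\in[1,a/\delta].$$
By (4.1), the bounds (4.2) hold. Hence $\chi=1$ along the solution, and (3.2) is solved. ∎

### Conventions for barriers

We extend $\Psi$ by zero above the shock. The following fact is then immediate.

**(T)** Suppose a smooth conical function $\underline\Psi$ touches $\Psi$ from below at a point with $y>0$. If the point is above the shock, then $\nabla\underline\Psi=0$. If it is on the shock, then $\nabla\underline\Psi\in[0,1]\nabla\Psi$, where $\nabla\Psi$ is the limit from $\Omega$.

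Our barriers are axisymmetric. Fix a unit vector $e$. Let $Z=X\cdot e>0$, and let $r$ be the tangent of the angle between $X$ and $e$. Let $e_r$ and $e_\varphi$ be the radial and azimuthal unit vectors about the axis, and put $e_\theta=(e_r-re)/\sqrt{1+r^2}$. For $G=Zg(r)$,
$$\nabla G=g\,e+\sqrt{1+r^2}\,g'e_\theta,\qquad Z\,D^2G=(1+r^2)g''\,e_\theta\otimes e_\theta+\frac{g'}r\,e_\varphi\otimes e_\varphi .$$
At a point where $v\cdot e_\varphi=0$, the vector $V$ is parallel to $e_\theta$, and so
$$Z\,\mathbf A:D^2G=\kappa\,(1+r^2)g''+g'/r. \tag{4.4}$$

## 5. The shock does not degenerate

**Lemma 4.** *There are $m_0,\delta_0>0$ such that, for all $\varepsilon$ and all $\delta\le\delta_0$, every tangent line of $f$ satisfies $m(\ell)\ge m_0$.*

*Proof.* A tangent line $\ell$ lies in $\mathcal L$ and satisfies $\ell(\xi_\pm)\ge0$. Since $j_a$ is convex, $\ell$ lies in the triangle of lines with vertices $0,\ell_+,\ell_-$. Thus
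$$\mathbf n_\ell\ \text{ is a convex combination of }\ -\mathbf e_y,\ \ P_+/a,\ \ P_-/a. \tag{5.1}$$
In particular $|\mathbf n_\ell|\le C_1$ for a fixed constant $C_1$.

Take $e=U/M$, and let $\mathcal C$ be the cone $\{r\le r_1\}$. For a unit vector $n$,
$$n\cdot X\ge0\ \text{ on }\mathcal C\quad\Longleftrightarrow\quad U\cdot n\ge M_1:=Mr_1/\sqrt{1+r_1^2}.$$
The upstream Mach cone is $r=r_M:=(M^2-1)^{-1/2}$. We shall take $r_1$ slightly larger than $r_M$, so that $1<M_1<U\cdot n_\pm$. Then $P_\pm\cdot X>0$ on $\mathcal C$. It follows that $d_\pm\cdot X>0$ on the cap $\mathcal C^+=\mathcal C\cap\{y\ge0\}$. So $\mathcal C^+$ is a compact subset of $\{\xi_-<\xi<\xi_+\}$.

We claim that $r_1$ and $\delta_0$ can be chosen so that $\mathcal C^+\subset\overline\Omega$. This implies the lemma. Indeed, concavity of $f$ then gives $\mathbf n_\ell\cdot X\ge0$ on $\mathcal C^+$, and (5.1) gives the same on $\mathcal C\cap\{y<0\}$. Hence $m(\ell)\ge m_0:=\mathsf J(M_1)/C_1>0$.

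On $\mathcal C^+$ we have $r\ge r_0:=\tan\alpha$. If $r_0>r_M$, take $r_1<r_0$, so that the cap is empty. Otherwise put
$$\beta(r)=\beta_0\sqrt{r^{-2}-r_M^{-2}+\beta_1},\qquad g(r)=\int_r^{r_1}\beta\qquad(r_0\le r\le r_1).$$
Choose the constants in the following order.

- Take $\beta_0$ so small that $g+(1+r)\beta<\min(a,M/2)$ and $\beta\le Mr/2$, whenever $\beta_1\le1$ and $r_1\le2r_M$.
- Take $\beta_1\in(0,1]$ so small that $M\beta_0\sqrt{\beta_1}>\beta_1r_M$.
- Take $r_1$ so close to $r_M$ that $M\beta(r_1)>\beta_1r_1$ and $\mathsf J(M_1)<\beta(r_1)$.
- Take $\delta_0<a/2$ with $2\delta_0C_1<\beta(r_1)$.

It suffices to show that $\Psi\ge Zg$ on $\mathcal C^+$. Otherwise there is $t>0$ such that $\underline\Psi=Z(g-t)$ touches $\Psi$ from below on $\mathcal C^+$. At the contact point $g\ge t$, so $r<r_1$. There are three cases.

*The point is on the wing.* Then $\underline\Psi_y\le\Psi_y=-a$. This contradicts $|\nabla\underline\Psi|<a$.

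*The point is on or above the shock.* Then $g=t$ and $\nabla\underline\Psi=-\sqrt{1+r^2}\,\beta e_\theta$. By (T), the point is on the shock, $n=-e_\theta$, and $|\nabla\Psi|\ge\beta(r_1)$. But then $U\cdot n\le M_1$, so
$$|\nabla\Psi|=\Theta(m)|\mathbf n_\ell|\le\max\big(\mathsf J(M_1),2\delta C_1\big)<\beta(r_1),$$
a contradiction.

*The point is in $\Omega$.* There $v=(M-g+t-r\beta)e+\beta e_r$. The choice of $\beta_0$ gives $|v|\le M$, hence $c\ge1$. It also gives $\sqrt{1+r^2}\,|V|\le Mr-\beta$. Therefore
$$\kappa\,(1+r^2)\ \ge\ 1+r^2-(Mr-\beta)^2\ \ge\ 1-\frac{r^2}{r_M^2}+Mr\beta\ >\ r^2\big(r^{-2}-r_M^{-2}+\beta_1\big).$$
Since $g''=\beta r^{-3}/(r^{-2}-r_M^{-2}+\beta_1)$ and $g'=-\beta$, formula (4.4) gives $\mathbf A:D^2\underline\Psi>0$. This contradicts $D^2\underline\Psi\le D^2\Psi$ and $\mathbf A:D^2\Psi=0$. ∎

**Fix $\delta=\min(\delta_0,m_0/2)$.** Then $\mu=m$ along the shock, so the true jump conditions hold. Moreover, on the shock $\nabla\Psi$ stays in a fixed compact subset of $\partial\mathcal K\setminus\{0\}$. From now on all constants are independent of $\varepsilon$.

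**Lemma 5.** *On $\overline{\Omega^*}$ we have $|v|^2\le M^2-2E(m_0)$ and $w\ge w_0>0$.*

*Proof.* Proposition 3(2) with $k=0$ gives $\phi\ge b-aj_a(0)>0$. The domains $\Omega^*$ are uniformly bounded, so $w\ge w_0$.

On the shock, $|v|^2=M^2-2E(J)$ with $J\ge m_0$. In the interior let $S=D^2\Phi$, and regard $\mathbf A$ as a function of $X$, homogeneous of degree zero. Differentiating (3.1) gives
$$\tfrac12\mathbf A:D^2|v|^2=\mathbf A:S^2-(V\cdot\nabla\mathbf A):S\ \ge\ -|\nabla\mathbf A|\,|V|\,|S| .$$
Take an orthonormal frame of $\omega^\perp$ whose first vector is along $V$. In it, (3.1) reads $S_{22}=-\kappa S_{11}$. Hence $|V||S|\le2|SV|=\big|\nabla|v|^2\big|$. The strong maximum principle now shows that $|v|^2$ attains its maximum on the boundary. ∎

In particular, the extension of $c$ to $|v|>M$ is never used.

## 6. Convergence beyond the sonic arcs

In this section suppose that $X_+$ is supersonic; the other tip is treated in the same way. Use the axis $e=v_+/|v_+|$. Then $\Sigma_+=T_+\cap\{r\ge r_s\}$ for some $r_s>0$. Put
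$$\Sigma_+(\nu)=T_+\cap\{r\ge r_s+\nu\},\qquad \Psi_+=P_+\cdot X .$$

**Lemma 6.** *There are $C_0,c_0>0$ such that*
$$0\le\Psi_+-\Psi\le C_0Z\,e^{-c_0(r-r_s)/\varepsilon}\quad\text{on }\Sigma_+ .$$

*Proof.* The lower bound is Proposition 3(2). Choose $C_0\ge\max_{\Sigma_+}\Psi_+/Z$, and choose $c_0$ with $c_0\,r(1+r^2)<1$ on $\Sigma_+$. Let $g=C_0e^{-c_0(r-r_s)/\varepsilon}$.

If the upper bound fails, there is $t>0$ such that $G=Z(g+t)$ touches $\Psi_+-\Psi$ from above on $\Sigma_+$. The contact point is not on $r=r_s$, by the choice of $C_0$. It is not on $\eta=\ell_+$, where $\Psi_+=0$.

*Suppose the point is in $\Omega$ or on the open wing.* Both $G$ and $\Phi-v_+\cdot X$, which equals $\Psi_+-\Psi$ on $\overline\Omega$, are even in $y$. So we have an interior contact in $\Omega^*$. There $v=v_++\nabla G$ and $D^2\Phi\le D^2G$. Since $g'<0$,
$$v\cdot e>|v_+|,\qquad \sqrt{1+r^2}\,|V|=(|v_+|+g+t)\,r+(1+r^2)|g'|>|v_+|\,r .$$
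Hence $c\le c_+$ and $|V|>|V_+|\ge c_+$. So $L>1$ and $\kappa=\varepsilon$. By (4.4),
$$0\le Z\,\mathbf A:D^2G=|g'|\big(c_0(1+r^2)-1/r\big)<0,$$
a contradiction.

*Suppose the point is on or above the shock.* By (T), $P_+-\nabla G\in\mathcal K$. Convexity of $H$ then gives $N_+\cdot\nabla G\ge0$.

On the other hand, $\nabla G$ is a positive combination of $v_+$ and $V_+=-|V_+|e_\theta$. On $T_+$ we have $v_+\cdot\omega>0$ and $n_+\cdot\omega\ge0$, so $n_+\cdot V_+\le n_+\cdot v_+$. By (2.2), both $N_+\cdot v_+$ and $N_+\cdot V_+$ are therefore at most
$$E'(|P_+|)\,v_+\cdot n_+-c_+^2 .$$
This is negative by (2.1). So $N_+\cdot\nabla G<0$, a contradiction. ∎

**Lemma 7.** *For each fixed $\nu>0$, $\ \sup_{\overline\Omega\cap\Sigma_+(\nu)}|v-v_+|\to0$ as $\varepsilon\to0$.*

*Proof.* Constants may depend on $\nu$.

First consider a shock point $(\xi,f(\xi))\in\Sigma_+(\nu/2)$. The shock is uniformly Lipschitz, and it can leave $T_+$ only through the side $O_+F_+$, where $r<r_s$. So for a fixed $\nu'>0$, the shock point over $\xi-\nu'$ lies in $\Sigma_+(\nu/4)$. By Lemma 6, $\ell_+-f=o(1)$ at both points. Concavity gives
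$$k_+\le f'(\xi)\le\frac{f(\xi)-f(\xi-\nu')}{\nu'}=k_++o(1).$$
Thus the tangent line tends to $\ell_+$. Hence $\nabla\Psi=m(\ell)\mathbf n_\ell\to P_+$ uniformly on this part of the shock.

Now let $u=\phi-\phi_+$ on $D=\overline{\Omega^*}\cap\Sigma_+(\nu/2)^*$. It solves $A^{ij}u_{ij}=0$ and has uniformly bounded gradient. By Lemma 6, $\varepsilon^{-3}\sup_D|u|\to0$. Fix a smooth function $\zeta(r)\ge0$ that vanishes for $r\ge r_s+\nu$ and exceeds the uniform bound for $|Du|^2$ at $r=r_s+\nu/2$. Put
$$F=|Du|^2+\varepsilon^{-3}u^2-\zeta .$$
By the previous paragraph, $F\le o(1)$ on $\partial D$.

At an interior maximum of $F$, the condition $DF=0$ gives $|D^2u\,Du|\le C$. Differentiate the equation in the direction $Du$. Since the first derivatives of the coefficients are uniformly bounded, we get $|A^{ij}u_{ijk}u_k|\le C|D^2u|$ at that point. As $A\ge\varepsilon I$,
$$0\ge A^{ij}F_{ij}\ge2\varepsilon|D^2u|^2-C|D^2u|+2\varepsilon^{-2}|Du|^2-C\ \ge\ 2\varepsilon^{-2}|Du|^2-C/\varepsilon .$$
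So $|Du|^2\le C\varepsilon$ there.

In all cases $\max_DF\le o(1)$. Hence $Du\to0$ uniformly where $\zeta=0$. ∎

## 7. Ellipticity

Write $\Lambda=L^2$, and regard $\Omega^*$ as a subset of the unit sphere.

**Lemma 8.** *There is $\delta_1>0$ with the following property. Let $\varepsilon\le\delta_1$, and let $B$ be a smooth function on the sphere, even in $y$, with $\|B\|_{C^2}\le\delta_1$. Then, except possibly at the tips, $\Lambda+B$ has no local maximum relative to $\overline{\Omega^*}$ at which $\Lambda\ge1-\delta_1$.*

*Proof.* In this proof $\nabla$ is the covariant derivative on the sphere, and $S$ is the restriction of $D^2\Phi$ to the tangent plane. Then $\nabla w=V$ and $\nabla V=S-wI$, and $\nabla S$ is totally symmetric. Bernoulli's law gives $\nabla h=-SV$. Therefore
$$c^2\nabla\Lambda=\Gamma\,SV-2wV,\qquad \Gamma=2+\Lambda\,\frac{d(c^2)}{dh}\ge2. \tag{7.1}$$
By Lemma 5, the quantities $c,w,\Gamma$ are bounded above and away from zero. At a maximum of the stated kind the same is true of $|V|$, and $\kappa\le2\delta_1$. All error terms below are uniform in $\varepsilon$.

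**Interior points.** Use an orthonormal frame whose first vector is along $V$, so that $\mathbf A=\operatorname{diag}(\kappa,1)$. We have $\nabla\Lambda=-\nabla B=O(\delta_1)$. Equations (7.1) and (3.1) then give
$$S_{11}=O(1),\qquad S_{12}=O(\delta_1),\qquad S_{22}=-\kappa S_{11}=O(\delta_1).$$
In particular $\mathbf AS=O(\delta_1)$, while $\nabla c^2$ and $\nabla\Gamma$ are $O(1)$. Differentiating $\mathbf A:S=0$ along $V$ gives
$$\mathbf A:\nabla_VS=-\kappa'\,(\nabla_V\Lambda)\,S_{11}+2(1-\kappa)S_{12}^2=O(\delta_1).$$
Now differentiate (7.1), contract with $\mathbf A$, and use $\mathbf A:S=0$:
$$\begin{aligned}c^2\,\mathbf A:\nabla^2\Lambda={}&-\mathbf A[\nabla c^2,\nabla\Lambda]+\mathbf A[\nabla\Gamma,SV]+\Gamma\,\mathbf A:\nabla_VS\\&+\Gamma\,\mathbf A:S^2-2\kappa|V|^2+2(1+\kappa)w^2 .\end{aligned}$$
The right side is $2w^2+O(\delta_1)$. At a maximum of $\Lambda+B$, the left side is at most $C\delta_1$. Since $w\ge w_0$, this is impossible for small $\delta_1$.

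**Shock points.** Let $t$ be the unit tangent to the shock curve on the sphere, and write $V=v_tt+v_nn$. By Lemma 4, (2.1) and compactness, there is a fixed $c_1>0$ such that
$$v_n\ge c_1,\qquad c^2-v_n^2\ge c_1,\qquad c^2\ge(1+c_1)\,v_nE' .$$
So $v_t^2=\Lambda c^2-v_n^2\ge c_1/2$ for small $\delta_1$.

Put $S'=\Gamma S/(2w)$. At the maximum, $\nabla(\Lambda+B)$ is a nonpositive multiple of the inward normal $n$. By (7.1),
$$S'V=V-\varkappa\,n+O(\delta_1)\quad\text{for some }\varkappa\ge0. \tag{7.2}$$
Differentiate $H(U-v)=0$ along the shock and use (2.2). This gives $E'S'_{tn}=t\cdot S'V$. Together with (7.2), it determines $S'$ up to errors $O(\delta_1)$:
$$S'_{tn}=\frac{v_t}{E'},\qquad S'_{tt}=1-\frac{v_n}{E'},\qquad S'_{nn}=1-\frac{v_t^2}{v_nE'}-\frac{\varkappa}{v_n}.$$
Equation (3.1) says that $\operatorname{tr}S'=(1-\kappa)S'[V,V]/|V|^2$. Substituting, we obtain
$$1+\kappa-\frac{\Lambda c^2}{v_nE'}+O(\delta_1)=\frac{\varkappa}{v_n}\Big(1-(1-\kappa)\frac{v_n^2}{|V|^2}\Big)\ \ge0 .$$
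The left side is at most $-c_1+O(\delta_1)$. This is a contradiction for small $\delta_1$. ∎

Put $\Sigma=\Sigma_+\cup\Sigma_-$. Fix a smooth even function $B\ge0$ whose zero set is exactly $\Sigma^*$. After multiplying it by a small constant, we may assume that $\|B\|_{C^2}\le\delta_1$, and that $L_\pm^2+B\le1$ at each tip that is not supersonic.

**Proposition 9.** $\displaystyle\limsup_{\varepsilon\to0}\ \sup_{\overline\Omega\setminus\Sigma}\,(L^2+B)\le1$.

*Proof.* Fix a small $\nu>0$. For each supersonic tip, remove from $\overline{\Omega^*}$ the points of $T_\pm^*$ with $r>r_s+\nu$. These points form a relatively open set, because $f\le\ell_\pm$ and $r<r_s$ on $O_\pm F_\pm$. Maximize $\Lambda+B$ over the remaining compact set, and suppose the maximum exceeds $1$.

The maximum point is not a tip, by Proposition 3(3) and the choice of $B$. At that point $\Lambda\ge1-\delta_1$, so by Lemma 8 it is not a local maximum relative to $\overline{\Omega^*}$. It must therefore lie on one of the arcs $r=r_s+\nu$. There $B=0$, and Lemma 7 gives $\Lambda\le1+C\nu+o(1)$. Let $\varepsilon\to0$, and then $\nu\to0$. ∎

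## 8. Proof of the theorem

Necessity was proved in Section 2.2. For existence, we now mark the regularized solutions with the index $\varepsilon$.

**The limit.** By Proposition 3(4) and (4.2), the functions $f_\varepsilon$, $\psi_\varepsilon$ and $W_\varepsilon$ are uniformly Lipschitz. Along a subsequence they converge locally uniformly to $f$, $\psi$ and $W$.

The limit $f$ is concave, with $W_0\lambda\le f\le W_1\lambda$. Since $\partial_s(sW_\varepsilon)=W_\varepsilon(1+sq_\varepsilon)\ge W_0$, the limit $W$ still defines a homeomorphism from the strip onto $\overline{\Omega^*}\setminus\{X_\pm\}$.

At a supersonic tip, Lemma 6 gives $\Psi=P_\pm\cdot X$ on $\Sigma_\pm$. So $\Sigma_\pm\subset\overline\Omega$, the flow there is uniform, and the shock there is $\eta=\ell_\pm$.

**The elliptic region.** Put $\mathcal E=\overline\Omega\setminus(\Sigma\cup\{X_+,X_-\})$. Take a point of $\mathcal E$. Since $B>0$ there, Proposition 9 provides $\varepsilon_0>0$ and a neighbourhood of the corresponding strip point on which $L_\varepsilon^2\le1-2\varepsilon_0$ for all small $\varepsilon$.

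On this neighbourhood the regularization is inactive. So $W_\varepsilon$ also solves (4.3) with the fixed parameter $\varepsilon_0$, and (E1) gives convergence in $C^\infty$.

Hence the limit flow and shock are smooth on $\mathcal E$. They satisfy (1.1), the wing condition, the jump conditions, and $L^2\le1-B<1$. The bounds of Proposition 3, Lemma 4 and Lemma 5 pass to the limit.

**Continuity at sonic arcs and sonic tips.** Suppose $\Sigma_+\neq\emptyset$; the other side is symmetric. Let $u=\phi-\phi_+$. By Proposition 3, on $\mathcal E$ we have
$$u\ge0,\qquad u_\xi\le0,\qquad u_\eta\le0 .$$
Near $\Sigma_+$ we also have $\xi>\xi_+^0$. Since $v_+=(v_+)_z\,(\xi_+^0,0,1)$ with $(v_+)_z>0$,
$$v_+\cdot(v-v_+)=(v_+)_z\big(u+(\xi_+^0-\xi)u_\xi-\eta u_\eta\big)\ge0 .$$
Thus $|v|^2\ge|v_+|^2+|v-v_+|^2$, and in particular $c\le c_+$. Ellipticity gives $|v|^2\le w^2+c^2$. Hence
$$|v-v_+|^2\le w^2+c_+^2-|v_+|^2 .$$
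The right side is continuous on $\overline\Omega$, because $w=\Phi/|X|$. It vanishes at the points of $\Sigma_+$ where $L_+=1$. So $v\to v_+$ at the sonic arc, including its endpoints, and at a sonic tip.

**Continuity at subsonic tips.** Near such a tip, $B$ is bounded below by a positive constant, so the equation is uniformly elliptic there. The gradient is bounded, and $f$ is concave with tangent lines in $\mathcal L$. Step 5 of Section 4 therefore applies to the limit, in the part of $\Omega^*$ near the tip. It shows that $v$ is continuous there, with value $v_\pm$.

**Conclusion.** We have shown that $\phi\in C^1(\overline\Omega)$. Since $\psi_\eta\le-\delta$, it follows that $f\in C^1[\xi_-,\xi_+]$, and $f'(\xi_\pm)=k_\pm$. Lemma 5 gives $\rho>1$ on $\overline\Omega$.

The field $\rho v$ is continuous, and it is smooth and divergence-free on each side of the sonic arcs. So (1.1) holds in distributions. The boundary conditions hold everywhere by continuity. Thus $(f,\phi)$ is an attached-shock solution with properties 1 and 2, and property 4 is Proposition 3(4).

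It remains to exclude a straight segment of the shock in $\mathcal E$. On such a segment $\nabla\Psi=m(\ell)\mathbf n_\ell$ would be constant. By (E2), $v$ would be constant near the segment, and then throughout the connected set $\Omega\setminus\Sigma$. But the closure of this set contains points where $v=v_+$ and points where $v=v_-$, and $(v_-)_x<0<(v_+)_x$. This contradiction proves property 3 and completes the proof. ∎

## References

1. K. Astala, T. Iwaniec, G. Martin, *Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane*, Princeton University Press, 2009.
2. D. A. Babaev, Numerical solution of the problem of supersonic flow past the lower surface of a delta wing, *AIAA J.* 1 (1963).
3. M. Bae, G.-Q. Chen, M. Feldman, Prandtl–Meyer reflection configurations, transonic shocks, and free boundary problems, *Mem. Amer. Math. Soc.* 301 (2024).
4. G.-Q. Chen, M. Feldman, Global solutions of shock reflection by large-angle wedges for potential flow, *Ann. of Math.* 171 (2010), 1067–1182; and *The Mathematics of Shock Reflection-Diffraction and von Neumann's Conjectures*, Princeton University Press, 2018.
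5. G.-Q. Chen, M. Feldman, W. Xiang, Convexity of self-similar transonic shocks and free boundaries for the Euler equations for potential flow, *Arch. Ration. Mech. Anal.* 238 (2020).
6. S. Chen, Linear approximation for supersonic flow past a delta wing, *J. Differential Equations* 140 (1997).
7. S. Chen, C. Yi, Global solutions for supersonic flow past a delta wing, *SIAM J. Math. Anal.* 47 (2015).
8. V. Elling, Counterexamples to the sonic criterion, *Arch. Ration. Mech. Anal.* 194 (2009).
9. V. Elling, T.-P. Liu, The ellipticity principle for self-similar potential flows, *J. Hyperbolic Differ. Equ.* 2 (2005).
10. V. Elling, T.-P. Liu, Supersonic flow onto a solid wedge, *Comm. Pure Appl. Math.* 61 (2008).
11. L. R. Fowell, Exact and approximate solutions for the supersonic delta wing, *J. Aeronaut. Sci.* 23 (1956).
12. M. Han, B. Long, H. Yuan, Supersonic flow of a Chaplygin gas past a conical wing with Λ-shaped cross sections, arXiv:2603.10401.
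13. G. M. Lieberman, *Oblique Derivative Problems for Elliptic Equations*, World Scientific, 2013.
14. G. M. Lieberman, N. S. Trudinger, Nonlinear oblique boundary value problems for nonlinear elliptic equations, *Trans. Amer. Math. Soc.* 295 (1986), 509–546.
15. B. Long, Global solutions for supersonic flow of a Chaplygin gas past a conical wing with a shock wave detached from the leading edges, arXiv:2503.03406.
16. B. Long, C. Yi, Supersonic flow of Chaplygin gas past a delta wing, arXiv:2012.13596.
17. B. Long, C. Yi, The ellipticity principle for 3-D steady potential flow in conical coordinates (in Chinese).
18. S. Smale, An infinite dimensional version of Sard's theorem, *Amer. J. Math.* 87 (1965), 861–866.
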